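\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\cX}{{\mathscr X}}
\newcommand{\cY}{{\mathscr Y}}
\newcommand{\cO}{{\mathscr O}}
\newcommand{\cH}{{\mathscr H}}
\newcommand{\cJ}{{\mathscr J}}
\newcommand{\cN}{{\mathscr N}}
\newcommand{\cU}{{\mathscr U}}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gp}{\mathfrak p}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\newcommand{\G}{\mathbf G}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bLambda}{\bar\Lambda}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\ra}{\rightarrow}
\newcommand{\iso}{\cong}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\length}{length}

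\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\phi}{\varphi}

\begin{document}

\title[The resolution property in positive characteristic]{The Resolution
Property for Smooth Deligne--Mumford Stacks in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\cX$ be a smooth, separated Deligne--Mumford stack of finite type over
a field of positive characteristic.  We prove that every coherent sheaf on
$\cX$ is a quotient of a vector bundle.  It follows that $\cX$ is the
quotient of a quasi-affine scheme by $\GL_n$, and that every torsion class
in $H^2(\cX,\G_m)$ comes from an Azumaya algebra.

No assumption is made on the coarse space or on the stabilizers, which may
be wild and generically non-trivial.  This answers the questions of Totaro
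and of Edidin--Hassett--Kresch--Vistoli for these stacks.  The main step
removes the singularities of a twisted sheaf by deforming it over an
exterior algebra.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
A noetherian algebraic stack has the {\em resolution property} if each of
its coherent sheaves is a quotient of a vector bundle.  By theorems of
Totaro~\cite{Tot} and Gross~\cite{Gro}, a stack with affine stabilizers has
this property exactly when it is of the form $[Q/\GL_n]$ with $Q$
quasi-affine.  Totaro asked whether this is always the case when the
diagonal is finite.  A weaker form of the question goes back to Edidin,
Hassett, Kresch and Vistoli~\cite{EHKV}: is every separated
Deligne--Mumford stack the quotient of an algebraic space by $\GL_n$?  For
gerbes banded by roots of unity, they showed that this amounts to
Grothendieck's question of whether the Brauer group $\Br$ of Azumaya
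algebras is the whole torsion subgroup $\Br'$ of $H^2(\,\cdot\,,\G_m)$.

\subsection{}
For smooth stacks, the answer is known when an ample line bundle is
available.
\vspace{2mm}

\noindent
{\bf Theorem (Kresch--Vistoli~\cite{KV}, Bragg--Hall--Mathur~\cite{BHM}).}
{\em
A smooth, separated Deligne--Mumford stack of finite type over a field has
the resolution property if its coarse space is quasi-projective.}
\vspace{2mm}

Kresch and Vistoli treated generically tame stacks, and the wild case is
due to Bragg, Hall and Mathur.  Olander and Olsson~\cite{OO} have since
obtained a version in mixed characteristic.  These results depend on
Gabber's theorem~(\cite{dJ}) that $\Br=\Br'$ on a scheme with an ample line
bundle.

Much less is known without quasi-projectivity.  There are positive results
for surfaces~(\cite{Sch}, \cite{Mat1}), results that hold away from a
subset of codimension three~(\cite{Mat2}), and constructions of twisted
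bundles of infinite rank~(\cite{dJLS}).  The equality $\Br=\Br'$ is listed
as open in~\cite{BHM} for smooth separated threefolds, and the resolution
property is listed as open in the survey~\cite{AH} for smooth separated
algebraic spaces.

\subsection{}
In this paper we remove the hypothesis of quasi-projectivity in positive
characteristic.  Our main results are the following.

\begin{theorem}
\label{thm:main1}
Let $\cX$ be a smooth, separated Deligne--Mumford stack of finite type over
a field of characteristic $p>0$.  Then $\cX$ has the resolution property.
In particular, $\cX\iso[Q/\GL_n]$ for a quasi-affine scheme $Q$.
\end{theorem}

\begin{theorem}
\label{thm:main2}
Under the same assumptions, $\Br(\cX)=\Br'(\cX)$.
\end{theorem}

\subsection{}
A stack as above is a gerbe over a stack whose generic stabilizers are
trivial, and the proof has one part for the base and one for the gerbe.
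The first part works in any characteristic.

\begin{theorem}
\label{thm:base}
Let $Y$ be a smooth, separated algebraic space of finite type over a field,
with an action of $\GL_r$.  Then $[Y/\GL_r]$ has the resolution property.
\end{theorem}

After passing to a torus bundle, the global functions on $Y$ embed it away
from codimension two.  We show by a Newton iteration that the Taylor
coefficients of these functions at a point, up to a fixed order, determine
that point continuously.  This forces the bundle of frames of that order to
be quasi-affine.

\subsection{}
The second part is where Frobenius enters.

\begin{theorem}
\label{thm:gerbe}
Let $\cY$ be a smooth, separated, connected Deligne--Mumford stack of
finite type over $\bar\F_p$ which has the resolution property, and let
$\ell\neq p$ be a prime.  Then every $\mu_\ell$-gerbe over $\cY$ carries a
non-zero twisted vector bundle.
\end{theorem}

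As in de Jong's proof of Gabber's theorem~\cite{dJ}, we start from a
twisted coherent sheaf $G$ and shrink the locus where it is not locally
free.  His argument uses general sections of an ample line bundle.  Ours
uses deformations instead.  Suppose that on the punctured henselian
neighborhood of a singular point there is an extension
\[ 0\ra G\ra E\ra G\ra 0, \]
that is, a deformation of $G$ over the dual numbers.  It need not extend to
the whole stack.  We show that it does extend once the dual numbers are
enlarged to the exterior algebra of a suitable vector bundle.  An exterior
algebra is free over the dual numbers, so the resulting global sheaf has
the singularity of $E$ in place of that of $G$.  It then remains to find a
$G$ whose singularity disappears after finitely many self-extensions.  We
build it from Frobenius push-forwards.

\subsection{}
Several of the tools are classical.  The iteration in
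Section~\ref{sec:frames} is modeled on the Newton method of Tougeron and on
the Nash--Moser scheme, and its estimates come from Huneke's uniform
Artin--Rees theorem~\cite{Hun}.  That Frobenius push-forward makes local
cohomology small compared to the rank is the idea behind the construction
of graded Cohen--Macaulay modules by Hartshorne and Peskine--Szpiro
(see~\cite{Hoc}).  The decomposition into syzygies of the residue field in
Section~\ref{sec:frob} is of the kind studied by Horrocks~\cite{Hor} and
Goto~\cite{Goto}.  The reduction from general gerbes to cyclic ones
follows~\cite{KV} and~\cite{BHM}, and for gerbes banded by $\Z/p\Z$ we use
a theorem from~\cite{BHM}.

\subsection{}
Section~\ref{sec:prelim} collects the facts we need on the resolution
property and on twisted sheaves.  Theorem~\ref{thm:base} is proved in
Section~\ref{sec:frames}.  Section~\ref{sec:glue} shows how to make a local
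self-extension global, and Section~\ref{sec:frob} constructs the sheaf to
which this is applied.  The remaining theorems are proved in
Section~\ref{sec:proofs}.
\vspace{2mm}

\noindent\textbf{Conventions.}
Vector bundles have finite rank.  On algebraic spaces and Deligne--Mumford
stacks we use the \'etale topology.

\section{Twisted sheaves and the resolution property}
\label{sec:prelim}

In this section we recall some standard results.  References for them
are~\cite{Tot}, \cite{Gro}, \cite[Section 2]{BHM} and, for twisted sheaves,
\cite{Lie}.  All stacks are noetherian, with affine diagonal, and defined
over a field.

\subsection{}
\label{subsec:perm}
We will use the following permanence properties.
\begin{enumerate}
\item If $\cX\ra\cY$ is quasi-affine and $\cY$ has the resolution property,
then so does $\cX$.  In particular $[Q/H]$ has it when $Q$ is quasi-affine
and $H$ is an affine algebraic group.
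\item If $f:\cX\ra\cY$ is finite, flat and surjective and $\cX$ has the
resolution property, then so does $\cY$.  Indeed, a surjection $V\ra f^!M$
yields a surjection $f_*V\ra M$.  Hence, for a stack of finite type over a
field, the property can be checked over the algebraic closure.
\item Let $\cX\ra\cY$ be a gerbe with finite \'etale relative inertia, and
let $E$ be a vector bundle of rank $r$ on $\cX$ on whose fibers the
relative inertia acts faithfully.  If $\cY$ has the resolution property,
then so does $\cX$.
\end{enumerate}
For (3), note that the frame bundle of $E$ is, locally on $\cY$, the
quotient of an affine scheme by a free action of a finite group.  Thus
$\cX\ra\cY\times B\GL_r$ is affine.  Since $\cY\iso[Q/\GL_n]$ with $Q$
quasi-affine, (1) applies.

\subsection{}
\label{subsec:twisted}
Let $\cX\ra\cY$ be a $\mu_n$-gerbe, with $n$ invertible.  A quasi-coherent
sheaf on $\cX$ is the direct sum of its weight spaces under $\mu_n$.  We
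call it {\em twisted} if it has weight one, and {\em untwisted} if it has
weight zero.  Untwisted sheaves are the same as sheaves on $\cY$.  The
class of the gerbe in $H^2(\cY,\G_m)$ lies in $\Br(\cY)$ if there is a
twisted vector bundle $E$ of everywhere positive rank, an Azumaya algebra
being given by $\End(E)$.

If $\cX$ is a smooth, connected Deligne--Mumford stack, it has a twisted
reflexive sheaf of positive rank.  To obtain one, push forward the
structure sheaf of an affine \'etale chart, and take the double dual of a
non-zero coherent subsheaf of its part of weight one.

\subsection{}
\label{subsec:quoted}
We will also need three theorems.
\begin{enumerate}
\item (\cite[Theorem 2.18]{EHKV}.)  A smooth Deligne--Mumford stack of
finite type over a field, with trivial generic stabilizers, is of the form
$[Y/\GL_r]$ for an algebraic space $Y$.
\item (\cite[Theorem A]{BHM}.)  A $\G_a$-gerbe over a quasi-compact stack
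with affine diagonal and the resolution property has the resolution
property.
\item (\cite[Theorem 4.12]{Hun}.)  Let $A$ be a ring essentially of finite
type over a noetherian local ring, and let $M'\subseteq M$ be finite
$A$-modules.  There is an integer $c$ such that
$J^iM\cap M'\subseteq J^{i-c}M'$ for {\em all} ideals $J$ and all $i\geq c$.
\end{enumerate}

\section{Frames of high order}
\label{sec:frames}

In this section we prove Theorem~\ref{thm:base}.  The ground field $k$ is
algebraically closed, of any characteristic.

\subsection{}
Let $Y$ be a smooth, separated, connected algebraic space of finite type
and dimension $d$ over $k$.  For $i\geq 2$ put
\[ \Delta_i=\Spec k[x_1,\ldots,x_d]/(x)^i, \]
and let $P_i(Y)$ be the space of maps $\Delta_i\ra Y$ whose differential at
the origin is invertible.  Evaluation at the origin makes $P_i(Y)$ a torsor
over $Y$ under the group $H_i$ of automorphisms of $\Delta_i$ fixing the
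origin.  This group is smooth, connected and affine.

\begin{proposition}
\label{prop:qaff}
Assume there are a morphism $\phi:Y\ra\A^N$ and an open set
$\Omega\subseteq\A^N$ such that $\phi^{-1}(\Omega)\ra\Omega$ is a closed
immersion, and such that the complement of $\phi^{-1}(\Omega)$ in $Y$ has
codimension at least two.  Then $P_i(Y)$ is a quasi-affine scheme for some
$i$.
\end{proposition}

\subsection{}
\label{subsec:complex}
Let $g=(g_1,\ldots,g_M)$ generate the ideal of the closure of $\phi(Y)$.
The sequence
\[ 0\ra T_Y\stackrel{d\phi}{\longrightarrow}\cO_Y^N
\stackrel{dg}{\longrightarrow}\cO_Y^M \]
is exact on $\phi^{-1}(\Omega)$.  Both $T_Y$ and the kernel of $dg$ are
reflexive, so it is exact on all of $Y$.

Choose an \'etale surjection $U\ra Y$ with $U$ affine, let $D=k[[z]]$, and
pull the sequence back to the ring $A=\Gamma(U,\cO_U)\otimes_kD$.  Let
$c\geq 1$ be a constant as in~(\ref{subsec:quoted}.3) for both of the
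submodules $d\phi(T_Y\otimes A)\subseteq A^N$ and $dg(A^N)\subseteq A^M$.
Put $m=4c$.

Given $u\in U(k)$ and formal coordinates $x$ at $u$, the completion of $A$
at $(u,0)$ is $\hat A=D[[x]]$, and we regard $\phi$ as an element of
$\hat A^N$.  The sequence stays exact over $\hat A$.  Ideals of finite
colength in $\hat A$ are extended from $A$, so by flatness the constant $c$
works for all of them, independently of $u$.

\begin{lemma}
\label{lem:newton}
Let $s\in\hat A^N$ satisfy
\[ s\equiv\phi\bmod (x)^{2m}+(z^{2m}),\qquad g(s)\equiv 0\bmod (x)^{2m}. \]
Then $s(0)=\phi(a)$ in $D^N$ for some $a\in(zD)^d$.
\end{lemma}

\begin{proof}
For each $\nu\geq 2$ we construct $a_\nu\in(zD)^d$ and $s_\nu\in\hat A^N$
such that, with $\gp_\nu=(x-a_\nu)$ and $J_\nu=\gp_\nu+(z^\nu)$,
\[ s_\nu\equiv\phi\bmod J_\nu^m,\qquad g(s_\nu)\equiv0\bmod\gp_\nu^{2m},
\qquad s_\nu(a_\nu)=s(0). \]
Start with $a_2=0$ and $s_2=s$.

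Given $a_\nu$ and $s_\nu$, write $J=J_\nu$ and $e=s_\nu-\phi$.  Since
$g(\phi)=0$, Taylor's formula shows that $dg(e)\equiv0\bmod J^{2m}$.  By
the choice of $c$ we have $dg(e)=dg(e')$ for some
$e'\equiv0\bmod J^{2m-c}$.  By exactness $e-e'=d\phi(v)$ for a vector field
$v=\sum v_i\,\partial/\partial x_i$.  Using $c$ once more, we see that
$v_i\in J^{m-c}$.

As $m-c\geq2$, the substitution $x_i\mapsto x_i-v_i$ is a $D$-automorphism
$\theta$ of $\hat A$, and $\theta(J)=J$.  We have
\[ \theta(\phi)\equiv\phi-d\phi(v)\bmod J^{2m-2c},\qquad
\theta(e)\equiv e\bmod J^{2m-c-1}. \]
Put $s_{\nu+1}=\theta(s_\nu)$, and define $a_{\nu+1}$ by
$\gp_{\nu+1}=\theta(\gp_\nu)$.  The second and third conditions are
preserved, and adding the two congruences gives
\[ s_{\nu+1}\equiv\phi\bmod J^{2m-2c}=J^{3m/2}. \]
Now $J=\gp_{\nu+1}+(z^\nu)$, and $\nu(3m/2-i)\geq(\nu+1)(m-i)$ for
$0\leq i\leq m$.  Hence $J^{3m/2}\subseteq J_{\nu+1}^m$, which is the first
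condition.

The two descriptions of $J$ show that $a_{\nu+1}\equiv a_\nu\bmod z^\nu$,
so the $a_\nu$ converge to some $a$.  Since
$\phi(a_\nu)\equiv s(0)\bmod z^{\nu m}$, we get $\phi(a)=s(0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:qaff}]
Let $P=P_{2m}(Y)$.  Composition with $\phi$ maps $P$ to the affine space
$\Gamma(\Delta_{2m},\cO)^N$.  This map is an immersion on the part
$P^\circ$ of $P$ lying over $\phi^{-1}(\Omega)$.  Let $Z$ be the
normalization of the closure of its image.  Then $Z$ is affine, and we
obtain a morphism $\psi:P\ra Z$ which identifies $P^\circ$ with an open
subset of $Z$.

Embed $Y$ as an open subspace of a proper algebraic space
$\bar Y$~(\cite{CLO}).  Let $\Sigma\subseteq Z\times\bar Y$ be the closure
of the graph of $P^\circ\ra Y$.  Take $\gamma\in P(k)$, lying over
$y\in Y$.  We claim that $(\psi(\gamma),y)$ is the only point of $\Sigma$
over $\psi(\gamma)$.

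Let $(\psi(\gamma),y')\in\Sigma(k)$.  Choose a $k$-morphism
$\Spec D\ra\Sigma$ which sends the closed point there and the generic point
into $P^\circ$.  After substituting $z^{2m}$ for $z$, it is constant modulo
$z^{2m}$.  Its image in affine space is a tuple of polynomials
$s\in D[x]^N$.  It satisfies $g(s)\equiv0\bmod(x)^{2m}$, because these
equations hold on $P$.  Choose $u\in U$ over $y$, and formal coordinates at
$u$ which extend the frame $\gamma$.  Then Lemma~\ref{lem:newton} applies
to $s$.  It gives a point $a\in Y(D)$ which specializes to $y$ and
satisfies $\phi(a)=s(0)$.  The generic point of $s(0)$ lies in $\Omega$,
over which $\phi$ is a closed immersion.  Therefore $a$ agrees generically
with the composite $\Spec D\ra\Sigma\ra\bar Y$.  Since $\bar Y$ is
separated, $y'=y$, as claimed.

The morphism $\Sigma\ra Z$ is proper and birational, and $Z$ is normal.  By
the claim and Zariski's main theorem, it is an isomorphism over a
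neighborhood of $\psi(P)$.  Consequently the projection $P\ra Y$ factors as
\[ P\stackrel{\psi}{\longrightarrow}Z'\longrightarrow Y \]
for an open set $Z'\subseteq Z$.  The composite is affine and $Z'\ra Y$ is
separated, so $P\ra Z'$ is affine.  As $Z'$ is quasi-affine, so is $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
By~(\ref{subsec:perm}.2) we may assume that the field is algebraically
closed, and then that $Y$ is connected.  A separated algebraic space of
finite type is a scheme away from codimension
two~(\cite[Tag 0ADD]{Stacks}).  So there are non-empty affine open
subschemes $U_1,\ldots,U_t$ of $Y$ whose union has complement of
codimension at least two.  The inclusions $U_j\ra Y$ are affine and $Y$ is
smooth, so $Y\setminus U_j$ is the support of an effective Cartier divisor
$D_j$.

Replacing $D_j$ by a multiple, we may assume that $\cO_Y(D_j)$ is
$\GL_r$-linearized.  Indeed, this can be done on the schematic locus of
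$Y$, which is an invariant normal variety~(\cite{Bri}), and the
linearization extends across codimension two.  Let $Y_1\ra Y$ be the
$\G_m^t$-torsor which trivializes these line bundles.

The equation of $D_j$ is a function $f_j$ on $Y_1$.  Its non-vanishing
locus is affine, with coordinate ring $\Gamma(Y_1,\cO)[1/f_j]$.  Choose
finitely many global functions, including the $f_j$, which together with
$1/f_j$ generate this ring for every $j$.  They define a morphism
$\phi:Y_1\ra\A^N$.  It satisfies the hypotheses of
Proposition~\ref{prop:qaff}, with $\Omega$ the union of the sets
$\{f_j\neq0\}$.  So $P_i(Y_1)$ is quasi-affine for some $i$.  Since
\[ [Y/\GL_r]\iso[P_i(Y_1)/(\GL_r\times\G_m^t\times H_i)], \]
we conclude by~(\ref{subsec:perm}.1).
\end{proof}

\section{Deformations over an exterior algebra}
\label{sec:glue}

In this section we show that a self-extension of a twisted bundle, given
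only near one point of the boundary, can be realized by a global twisted
bundle, up to a tensor factor which is free near that point.

\subsection{}
\label{subsec:setup}
Here and in Section~\ref{sec:frob}, $k=\bar\F_p$ and $\cX\ra\cY$ is a
$\mu_\ell$-gerbe as in Theorem~\ref{thm:gerbe}.  Thus every untwisted
coherent sheaf on $\cX$ is a quotient of an untwisted vector bundle.  Let
$\pi:\cX\ra X$ be the coarse space.  It is a separated algebraic space, and
\'etale locally on $X$ the stack $\cX$ is the quotient $[\Spec A/\Gamma]$
of an affine scheme by a finite group~(\cite[2.2.3]{AV}).

For an $A$-linear endomorphism $u$ of an equivariant $A$-module, write
\[ \Tr(u)=\sum_{\gamma\in\Gamma}\gamma u\gamma^{-1}. \]
If the identity of a module is a trace, the same holds for its tensor
product with any equivariant module, and all these have vanishing higher
$\Gamma$-cohomology.  A finite-dimensional representation over $k$ is
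projective exactly when its identity is a trace (Higman's criterion).  The
next lemma takes care of the wild stabilizers.

\begin{lemma}
\label{lem:steinberg}
There is a non-zero untwisted vector bundle $W_0$ on $\cX$ whose identity
is a trace in every presentation $\cX\times_XX'=[\Spec A/\Gamma]$, with
$X'$ affine and \'etale over $X$.
\end{lemma}

\begin{proof}
Let $W$ be a vector bundle on $[\Spec A/\Gamma]$, and suppose that its
fiber at a closed point $x$ is a projective representation of the
stabilizer.  Then the identity of the restriction of $W$ to the orbit of
$x$ is a trace $\Tr(\bar u)$.  Lift $\bar u$ to an endomorphism $u$ of $W$.
The function $f=\det\Tr(u)\in A^\Gamma$ does not vanish at $x$, and
multiplying by the adjugate of $\Tr(u)$ shows that $f\cdot\id$ is a trace.
This has two consequences.  First, the fibers of $W$ are projective at all
closed points near $x$, since a trace for $\Gamma$ is a trace for each
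subgroup.  Second, if all closed fibers are projective, the functions $f$
generate the unit ideal of $A^\Gamma$, and $\id$ is a trace.

Now write $\cY=[Q/\GL_r]$.  The stabilizer of a $k$-point of $\cY$ is a
finite subgroup of $\GL_r(k)$, so it lies in some $\GL_r(\F_q)$.  The
Steinberg module for $q$ is an algebraic representation of $\GL_r$ whose
restriction to $\GL_r(\F_q)$ is projective~(\cite[Chapter 9]{Hum}).  It
defines an untwisted bundle on $\cX$.  Since $\ell\neq p$, this bundle has
projective fiber at the given point, and hence at all closed points nearby.
Finitely many such neighborhoods cover $\cX$, and we let $W_0$ be the
tensor product of the corresponding bundles.
\end{proof}

\subsection{}
\label{subsec:local}
Let $S\subset X$ be a non-empty reduced closed subspace of codimension at
least three, and let $\xi$ be a generic point of $S$.  A superscript
$\circ$ will denote the complement of the preimage of $S$.  Let $X^h$ be
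the henselization of $X$ at $\xi$.  Then
\[ \cX\times_XX^h=[\Spec R/\Gamma], \]
where $\Gamma$ is a finite group and $R$ is a regular local ring, finite
over $X^h$, of dimension $n\geq3$.  (Pull back an affine \'etale chart of
$\cX$ to $X^h$.  A local component which is finite over $X^h$ is a finite
\'etale cover of $\cX\times_XX^h$, and $\Spec R$ is its Galois closure.)
The group $\mu_\ell(k)$ is central in $\Gamma$ and acts trivially on $R$.

Let $\gm$ be the maximal ideal of $R$, let $\kappa=R/\gm$, and put
$\cU=\Spec R\setminus\{\gm\}$.  Equivariant $R$-modules are modules over
the skew group ring $\Lambda=R\rtimes\Gamma$.  We write
\[ \bLambda=\Lambda/\gm\Lambda,\qquad \Ind M=\Lambda\otimes_RM, \]
and we denote the part of weight $w$ of a module by a superscript $(w)$.
As $\Lambda$ is finite over a henselian local ring, finite
$\Lambda$-modules have projective covers and satisfy the Krull--Schmidt
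theorem.

For a $\Lambda$-module $M$, the projection formula reads
$M\otimes_R\Lambda\iso\Ind M$, with the diagonal action on the left.  If
$\id_M=\Tr(u)$, then $M$ is a direct summand of $\Ind M$, by means of
$v\mapsto\sum\gamma\otimes u(\gamma^{-1}v)$.  If moreover $M$ is free over
$R$, it is therefore projective over $\Lambda$.

We identify a vector bundle on $\cU$ with its module of sections, which is
reflexive.  We call an equivariant bundle on $\cU$ {\em free} if this
module is free over $R$.  The direct image on $\cX$ of a vector bundle $G$
on $\cX^\circ$ is locally free at $\xi$ exactly when $G|_\cU$ is free.

\subsection{}
\label{subsec:W}
The module $\bLambda^{(0)}$ is a sheaf on the residual gerbe of $\cX$ at
$\xi$.  Extend it to an untwisted coherent sheaf supported over $S$, and
write that sheaf as a quotient of an untwisted vector bundle $W_1$.  We fix
\[ W=W_0\otimes W_1. \]
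Over $R$ the identity of $W$ is a trace, so $W$ is a projective
$\Lambda$-module.  It maps onto
$W_0\otimes\bLambda^{(0)}\iso(\bLambda^{(0)})^{\rk W_0}$, so it has
$\Lambda^{(0)}$ as a direct summand.

\subsection{}
A non-zero twisted equivariant bundle $M$ on $\cU$ will be called {\em
attainable} if there are a twisted vector bundle $G$ on $\cX^\circ$ and a
non-zero untwisted free bundle $T$ on $\cU$ such that
\[ G|_\cU\iso M\otimes T. \]
A {\em self-extension} of $M$ is the middle term of an exact sequence
$0\ra M\ra E\ra M\ra0$ of equivariant bundles on $\cU$.

\begin{proposition}
\label{prop:glue}
A self-extension of an attainable bundle is attainable.
\end{proposition}

The proof rests on the fact that the higher exterior powers of the algebra
of an \'etale neighborhood do not see $S$.

\begin{lemma}
\label{lem:conf}
Let $j:X'\ra X$ be \'etale, with $X'$ affine and $X'\times_XS\ra S$ an open
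immersion, and put $\cN=j_*\cO_{X'}$.  For $i\geq2$, the sheaf $\ext^i\cN$
is the direct image of a quasi-coherent sheaf under a morphism $C_i\ra X$
which factors through $X^\circ$, where $C_i$ is an affine scheme.  For
large $i$ it is zero.
\end{lemma}

\begin{proof}
The $i$-fold fiber power of $X'$ over $X$ is affine, and $\cN^{\otimes i}$
is the direct image of its structure sheaf.  For a transposition $\tau$,
the partial diagonal fixed by $\tau$ is open and closed.  Let $C_i'$ be the
complement of all these diagonals, and let $C_i$ be its quotient by the
symmetric group.  These schemes are affine, have no points over $S$, and
are empty for large $i$.  We have
\[ \ext^i\cN=\cN^{\otimes i}\Big/\sum_\tau(\cN^{\otimes i})^\tau. \]
Indeed, this formula holds for free modules, hence by Lazard's theorem for
flat ones.  The right hand side is a module over the symmetric functions.
A function supported on the diagonal fixed by $\tau$ is $\tau$-invariant,
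so this module is supported on $C_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:glue}]
A self-extension of $M$ gives one of $M\otimes T$, so we may assume that
$M=G|_\cU$.  Let $E$ be the self-extension, and let
$\epsilon\in H^1([\cU/\Gamma],\End G)$ be its class.  Consider the sheaf of
algebras
\[ \cH=\pi_*\End(G\otimes W) \]
on $X^\circ$.  The higher direct images of $\End(G\otimes W)$ vanish by
Lemma~\ref{lem:steinberg}, so $\epsilon\otimes\id_W$ comes from a class in
$H^1(X^{h\circ},\cH)$.  That class descends to a class
$e\in H^1(X'^\circ,\cH)$, where $j:X'\ra X$ is an affine \'etale
neighborhood of $\xi$ with trivial residue field extension.  After
shrinking $X'$ we are in the situation of Lemma~\ref{lem:conf}.

We first deform over the exterior algebra of $\cN$.  Let
$\cJ=\bigoplus_{i\geq1}\ext^i\cN$, and consider the sheaf of groups
$1+\cH\otimes\cJ$ on $X^\circ$.  The filtration by degree presents it as a
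finite tower of central extensions, with successive kernels
$\cH\otimes\ext^i\cN$.  For $i\geq2$ these kernels have no higher
cohomology on $X^\circ$ or on $X'^\circ$, because $C_i$ and
$C_i\times_XX'$ are affine.  Hence the map
\begin{equation}
\label{eq:linear}
H^1(\,\cdot\,,1+\cH\otimes\cJ)\ra H^1(\,\cdot\,,\cH\otimes\cN)
\end{equation}
is bijective on both $X^\circ$ and $X'^\circ$.  Since
$H^1(X^\circ,\cH\otimes\cN)=H^1(X'^\circ,\cH)$, the class $e$ lifts to a
class $\tilde e\in H^1(X^\circ,1+\cH\otimes\cJ)$.

Next we identify $\tilde e$ on $X'^\circ$.  The decomposition
$X'\times_XX'=X'\sqcup C_2'$ gives
\[ j^*\cN=\cO_{X'}\,\delta\oplus\cN', \]
where $\delta$ is the idempotent of the diagonal.  As $C_2'$ is affine and
lies over $X^\circ$, we have $H^1(X'^\circ,\cH\otimes\cN')=0$.  Thus the
image of $j^*\tilde e$ under~(\ref{eq:linear}) is $e\otimes\delta$.  Since
$\delta\wedge\delta=0$, the map $h\mapsto1+h\otimes\delta$ is a
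homomorphism.  By the injectivity of~(\ref{eq:linear}),
\begin{equation}
\label{eq:restrict}
j^*\tilde e=1+e\otimes\delta.
\end{equation}

Now we pass to finite rank.  The sheaf $\cN$ is the filtered union of its
coherent subsheaves, and both exterior powers and $H^1$ commute with
filtered colimits.  So there is a coherent $\cN_0\subseteq\cN$ such that
$\delta$ is a section of $j^*\cN_0$, the class $\tilde e$ is defined over
the exterior algebra of $\cN_0$, and~(\ref{eq:restrict}) holds over that
algebra.  The sheaf $(\pi^*\cN_0)^\vee$ is untwisted.  Write it as a
quotient of an untwisted vector bundle $V^\vee$, and dualize to get
\[ \sigma:\pi^*\cN_0\ra V. \]
The projection $j^*\cN_0\ra\cO_{X'}\delta$ is a linear form with value $1$
on $\delta$, and over $R$ it lifts to an element of $V^\vee$.  Therefore
$s=\sigma(\delta)$ is a $\Gamma$-invariant section of $V$ over $\Spec R$
which vanishes nowhere.

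By means of $\sigma$ and left multiplication, our sheaf of groups acts on
$G\otimes W\otimes\ext^\bullet V$.  Twisting this bundle by the torsor
$\tilde e$, we obtain a twisted vector bundle $\tilde G$ on $\cX^\circ$.
By~(\ref{eq:restrict}), its restriction to $\cU$ is obtained by twisting
with $\epsilon$, where a local section $h$ of $\End G$ acts as
$1+h\otimes(s\wedge\,\cdot\,)$.

Put $T'=W\otimes\ext^\bullet(V/Rs)$.  This is a projective
$\Lambda$-module, so the surjection $W\otimes\ext^\bullet V\ra T'$ splits.
A splitting gives
\[ W\otimes\ext^\bullet V=T'\oplus(s\wedge T'), \]
and $s\wedge\,\cdot\,$ maps the first summand isomorphically onto the
second and kills the second.  Hence $\tilde G|_\cU\iso E\otimes T'$.
\end{proof}

\section{Frobenius and the local structure of a singularity}
\label{sec:frob}

We keep the notation of Section~\ref{sec:glue}.  Our goal is the following
result.

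\begin{proposition}
\label{prop:free}
If $\cX^\circ$ has a non-zero twisted vector bundle, then it has one whose
restriction to $\cU$ becomes free after finitely many successive
self-extensions.
\end{proposition}

\subsection{}
\label{subsec:syz}
Let $P$ be a finite projective $\bLambda$-module.  Inducing the Koszul
resolution of $\kappa$ gives a minimal projective resolution of $\bLambda$
over $\Lambda$.  The minimal resolution of $P$ is a summand of a sum of
copies of it, so it has the form
\[ 0\ra Q_n(P)\ra\cdots\ra Q_0(P)\ra P\ra0, \]
and it is also minimal over $R$.  For $0\leq j\leq n-1$, let $Z_j(P)$ be
the bundle on $\cU$ defined by the image of $Q_{j+1}(P)\ra Q_j(P)$.  It is
additive in $P$, and it is twisted if $P$ is.  The bundles $Z_0(P)$ and
$Z_{n-1}(P)$ are given by the projective modules $Q_0(P)$ and $Q_n(P)$, and
on $\cU$ we have exact sequences
\begin{equation}
\label{eq:koszul}
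0\ra Z_{j+1}(P)\ra Q_{j+1}(P)\ra Z_j(P)\ra0,\qquad 0\leq j\leq n-2.
\end{equation}
For $1\leq i,j\leq n-2$, the group $H^i(\cU,Z_j(P))$ is $P$ if $i=j$, and
zero otherwise.  We write $Z_j$ for the analogous non-equivariant bundle
obtained from the Koszul resolution of $\kappa$.  Thus
$\Ind Z_j=Z_j(\bLambda)$, and after forgetting $\Gamma$ the bundle $Z_j(P)$
is a sum of copies of $Z_j$.

If $P$ is indecomposable and $1\leq j\leq n-2$, then $Z_j(P)$ is
indecomposable.  Indeed, in any decomposition one of the two summands has
$H^i=0$ for $1\leq i\leq n-2$, so it has depth $n$ and is free.  But $Z_j$
has no free summand: since $\Ext_R^{j+1}(\kappa,R)=0$, a linear form on it
extends to the $j$-th term of the Koszul complex, and so takes values in
$\gm$.

\subsection{}
For $j\in\Z/n\Z$ put
\[ B_j(P)=Z_j(P)\oplus Z_{j+1}(P), \]
so that $B_{n-1}(P)=Z_{n-1}(P)\oplus Z_0(P)$ is free.  From now on $P$ runs
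over the finitely many indecomposable twisted projective
$\bLambda$-modules.

\begin{lemma}
\label{lem:steer}
Assume that $M$ is the direct sum of a free bundle and of
\[ \bigoplus_P\bigoplus_{j\in\Z/n\Z}B_j(P)^{x_j(P)}, \]
where all $x_j(P)\geq1$.  Then $M$ becomes free after finitely many
self-extensions.
\end{lemma}

\begin{proof}
The split self-extension of $B_j(P)$ is $B_j(P)^2$.  It also has a
self-extension which is the sum of $B_j(P)$ and a free bundle.  For $j=n-1$
take the split one.  Otherwise, use~(\ref{eq:koszul}) to join $Z_j(P)$ in
the quotient to $Z_{j+1}(P)$ in the subbundle.  In one step we can
therefore replace each exponent $x$ by any integer between $x$ and $2x$,
independently of the others.  Since the exponents are positive, finitely
many steps make them all equal.

The result is a sum of a free bundle and of copies of the bundles
\[ K(P)=Z_0(P)\oplus\cdots\oplus Z_{n-1}(P), \]
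because $\bigoplus_jB_j(P)=K(P)^2$.  Using all the
sequences~(\ref{eq:koszul}) at once, we see that $K(P)$ has the
self-extension $Q_0(P)\oplus\cdots\oplus Q_n(P)$, which is free.
\end{proof}

\subsection{}
Let $q$ be a power of $p$ with $q\equiv1\bmod\ell$, and let $F_q$ denote
restriction of scalars along $f\mapsto f^q$, that is, push-forward by an
iterate of the absolute Frobenius.  This functor is exact, and it commutes
with \'etale localization and with $\Ind$.  It takes vector bundles to
vector bundles because $\cX$ is smooth over a perfect field, and it
preserves weights by the choice of $q$.  Put $b_q=[\kappa:\kappa^q]$.  Over
$R$, the functor $F_q$ multiplies lengths by $b_q$ and ranks by $q^nb_q$.
For a bundle $M$ on $\cU$ put
\[ h(M)=\sum_{j=1}^{n-2}\length_RH^j(\cU,M). \]
This number is finite, and $h(F_qM)=b_qh(M)$.

\begin{lemma}
\label{lem:frob}
Let $M$ be a non-zero twisted equivariant bundle on $\cU$.  For all large
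$q$, the modules $P_j=F_qH^j(\cU,M\otimes W)$, $1\leq j\leq n-2$, are
projective over $\bLambda$, and
\[ F_q(M\otimes W)\iso Q\oplus\bigoplus_{j=1}^{n-2}Z_j(P_j). \]
Here $Q$ is a projective $\Lambda$-module which has $(\Lambda^{(1)})^a$ as
a direct summand, for some $a\geq(q^n-2^nh(M))\,b_q$.
\end{lemma}

\begin{proof}
First forget the action of $\Gamma$, and let $M'$ be any bundle on $\cU$.
Dualizing a minimal free resolution of $M'^\vee$ gives a complex
$L^\bullet$ of finite free modules in degrees $0,\ldots,n-2$, with
$H^0(L^\bullet)=M'$ and with higher cohomology of finite length.  The
truncation $C=\tau_{\geq1}L^\bullet$ is isomorphic to
$\mathbf R\Gamma_\gm(C)$.  It is thus represented by a bounded complex of
$\gm$-power torsion modules and, after passing to a subcomplex, by a
bounded complex of modules of finite length.  For large $q$, applying $F_q$
to these modules gives $\kappa$-vector spaces.  Therefore
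\[ F_qC\iso\bigoplus_{j=1}^{n-2}\kappa^{h_j}[-j] \]
for certain integers $h_j$.

Splicing $F_qL^\bullet$ with a free resolution of $F_qM'$ gives a free
resolution of $F_qC$.  This resolution is the sum of shifted Koszul
complexes and a contractible complex.  Taking cycles in degree zero, we
obtain
\begin{equation}
\label{eq:plain}
F_qM'\iso R^a\oplus\bigoplus_{j=1}^{n-2}Z_j^{h_j}.
\end{equation}
Taking cohomology shows that $\sum h_j=b_qh(M')$.  Since $\rk Z_j\leq2^n$,
we have $a\geq(q^n\rk M'-2^nh(M'))\,b_q$.

Now take $M'=M\otimes W$.  The identity of $F_qM'$ is a trace, so $F_qM'$
is a direct summand of $\Ind F_qM'$.  By~(\ref{eq:plain}),
(\ref{subsec:syz}) and the Krull--Schmidt theorem, it is the sum of a
projective module $Q$ and of bundles $Z_j(P_j)$, with $P_j$ projective over
$\bLambda$.  Taking cohomology identifies $P_j$.

Finally, by~(\ref{subsec:W}) the bundle $M\otimes W$ has the summand
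$M\otimes\Lambda^{(0)}\iso(\Ind M)^{(1)}$.  So $F_qM'$ has the summand
$(\Ind F_qM)^{(1)}$, and~(\ref{eq:plain}), applied to $M$, gives the last
statement.
\end{proof}

\subsection{}
\label{subsec:L}
To apply Lemma~\ref{lem:steer}, we need the modules $P_j$ to be almost
independent of $j$.  This is arranged with the help of an auxiliary bundle.
Resolve the structure sheaf of the reduced closed substack over $S$ by
untwisted vector bundles, and let $L$ be the sum of the syzygy sheaves of
orders $2,\ldots,n-1$.  Then $L$ is an untwisted vector bundle on
$\cX^\circ$, and
\[ H^j(\cU,L)\iso\kappa\qquad\mbox{for }1\leq j\leq n-2, \]
as $\Lambda$-modules.

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Let $G$ be a non-zero twisted vector bundle on $\cX^\circ$, and put
\[ G_1=F_q(G\otimes W),\qquad G_2=F_{q'}(G_1\otimes L\otimes W). \]
These are twisted vector bundles on $\cX^\circ$.  We will show that
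$G_2|_\cU$ satisfies the hypothesis of Lemma~\ref{lem:steer} if first $q$,
and then $q'$, is taken large.  We omit the restriction to $\cU$ from the
notation.

By Lemma~\ref{lem:frob} we have $G_1=Q\oplus G_1'$.  The projective module
$Q$ has the summand $(\Lambda^{(1)})^a$, where $a/b_q\ra\infty$ as $q$
grows.  After forgetting $\Gamma$, the bundle $G_1'$ is a sum of
$b_qh(G\otimes W)$ of the bundles $Z_j$.  Hence
\[ h(G_1'\otimes L\otimes W)\leq Cb_q \]
for a constant $C$ independent of $q$.  We fix $q$ such that
$a\geq2Cb_q+3$.

By~(\ref{subsec:L}), for $1\leq j\leq n-2$ we have
\[ H^j(\cU,G_1\otimes L\otimes W)\iso(Q\otimes W\otimes\kappa)\oplus
H^j(\cU,G_1'\otimes L\otimes W). \]
The first summand does not depend on $j$.  It has $(\bLambda^{(1)})^a$ as a
summand, since $\Lambda^{(1)}\otimes W\iso(\Lambda^{(1)})^{\rk W}$.  Note
also that $F_{q'}\bLambda^{(1)}\iso(\bLambda^{(1)})^{b_{q'}}$, and that
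every $P$ occurs in $\bLambda^{(1)}$.  A second application of
Lemma~\ref{lem:frob} now gives, for large $q'$,
\[ G_2\iso Q'\oplus\bigoplus_P\bigoplus_{j=1}^{n-2}Z_j(P)^{m(P)+\nu_j(P)}, \]
where
\[ m(P)\geq ab_{q'},\qquad \nu(P):=\sum_j\nu_j(P)\leq Cb_qb_{q'}. \]
In particular $m(P)\geq2\nu(P)+3$.

For each $P$ define
\[ x_0=\lfloor m/2\rfloor,\qquad x_j=m+\nu_j-x_{j-1}\quad(1\leq j\leq n-2),
\qquad x_{n-1}=1. \]
By induction $|x_j-m/2|\leq\nu+1/2$ for $j\leq n-2$, so $1\leq x_j\leq m$
for all $j$.  The sum $\bigoplus B_j(P)^{x_j(P)}$ consists of the non-free
part of $G_2$ displayed above, together with the twisted projective module
\[ Q''=\bigoplus_P\left(Q_0(P)^{x_0(P)+1}\oplus Q_n(P)^{x_{n-2}(P)+1}\right). \]
It remains to see that $Q''$ is a summand of $Q'$.  With $q$ fixed,
$m(P)/b_{q'}$ is bounded independently of $q'$.  So $Q''$ is a summand of
$(\Lambda^{(1)})^{C'b_{q'}}$ for an integer $C'$ independent of $q'$.  On
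the other hand, by Lemma~\ref{lem:frob} the module $Q'$ has a summand
$(\Lambda^{(1)})^{a'}$ with $a'/b_{q'}\ra\infty$.  Thus $Q''$ is a summand
of $Q'$ for large $q'$, and Lemma~\ref{lem:steer} applies.
\end{proof}

\section{Proofs of the main theorems}
\label{sec:proofs}

\subsection{}
We begin with the existence of twisted vector bundles.

\begin{proof}[Proof of Theorem~\ref{thm:gerbe}]
Let $\cX$ be the gerbe.  Among the twisted reflexive sheaves of positive
rank on $\cX$~(\ref{subsec:twisted}), choose one for which the closed set
$S$ where it is not locally free is minimal.  Suppose that $S$ is not
empty.  It has codimension at least three, because $\cX$ is smooth.  Choose
a generic point $\xi$ of $S$, and use the notation
of~(\ref{subsec:local}).

By Propositions~\ref{prop:free} and~\ref{prop:glue}, some free bundle on
$\cU$ is attainable.  Thus there is a non-zero twisted vector bundle on
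$\cX^\circ$ whose restriction to $\cU$ is free.  Its direct image on $\cX$
is a twisted reflexive sheaf which is locally free outside $S$ and also at
$\xi$.  This contradicts the minimality of $S$.
\end{proof}

\subsection{}
We can now treat arbitrary stabilizers.

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
The stack $\cX$ descends to a smooth, separated Deligne--Mumford stack
$\cX_0$ of finite type over a smooth $\F_p$-subalgebra of the ground field,
and $\cX\ra\cX_0$ is affine.  By~(\ref{subsec:perm}.1)
and~(\ref{subsec:perm}.2), we may therefore assume that the ground field is
$\bar\F_p$, and that $\cX$ is connected.

By rigidification, $\cX$ is a gerbe with finite \'etale relative inertia
over a smooth, separated Deligne--Mumford stack $\cY$ whose generic
stabilizer is trivial~(\cite[Proposition 2.1]{Ols},
\cite[Appendix A]{AOV}).  By~(\ref{subsec:quoted}.1) we have
$\cY=[Y/\GL_r]$, and $Y$ is smooth and separated because it is a
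$\GL_r$-torsor over $\cY$.  So $\cY$ has the resolution property, by
Theorem~\ref{thm:base}.

It is now enough to prove the following statement.  Let $\cY$ be any
smooth, separated, connected Deligne--Mumford stack of finite type over
$\bar\F_p$ with the resolution property, and let $\cX\ra\cY$ be a gerbe
with finite \'etale relative inertia $I$.  Then $\cX$ has the resolution
property.  We use induction on the order of $I$.

If the fibers of $I$ have trivial center, then $I$ acts faithfully, by
conjugation, on the direct image of $\cO_I$ on $\cX$, and we conclude
by~(\ref{subsec:perm}.3).  Otherwise, choose a prime $\ell$ for which the
$\ell$-torsion $A$ of the center is non-trivial.  Rigidifying along $A$
factors $\cX\ra\cY$ into two gerbes, so by induction we may assume that
$I=A$.  In that case $I$ comes from a finite \'etale group over $\cY$.  By
(\ref{subsec:perm}.1) and~(\ref{subsec:perm}.2) we may replace $\cY$ by a
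connected finite \'etale cover, and so assume that this group is constant.
Rigidifying once more, we reduce to a gerbe banded by $\Z/\ell\Z$.

If $\ell=p$, the inclusion $\Z/p\Z\subset\G_a$ gives an affine morphism
from $\cX$ to a $\G_a$-gerbe over $\cY$.  We conclude
by~(\ref{subsec:quoted}.2) and~(\ref{subsec:perm}.1).  If $\ell\neq p$,
then $\Z/\ell\Z\iso\mu_\ell$, and Theorem~\ref{thm:gerbe} provides a vector
bundle on which this group acts faithfully.  We conclude
by~(\ref{subsec:perm}.3).

The presentation $\cX\iso[Q/\GL_n]$ follows from the theorem of Totaro and
Gross.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
We may assume that $\cX$ is connected.  Since $\Br(\cX)$ is a subgroup of
$\Br'(\cX)$, it is enough to treat a class $\alpha$ whose order $n$ is
either prime to $p$ or a power of $p$.

In the first case $\alpha$ is the class of a $\mu_n$-gerbe, which is again
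a smooth, separated Deligne--Mumford stack.  By Theorem~\ref{thm:main1}, a
twisted sheaf of positive rank on this gerbe is a quotient of a vector
bundle.  The part of weight one of that bundle is a twisted vector bundle
of positive rank, so $\alpha\in\Br(\cX)$.

In the second case, descending $\cX$ and $\alpha$ as in the previous proof,
we may assume that the ground field is $\F_p$.  The absolute Frobenius of
$\cX$ is then finite and flat, and it acts on $H^2(\cX,\G_m)$ as
multiplication by $p$.  So some iterate of it kills $\alpha$.  The direct
image of a trivializing twisted line bundle under this iterate is an
$\alpha$-twisted vector bundle of positive rank.
\end{proof}

\subsection{}
We end with the limits of the method.  Theorem~\ref{thm:base} holds in
every characteristic, and the deformation argument of
Section~\ref{sec:glue} does not use Frobenius.  Positive characteristic is
essential in Lemma~\ref{lem:frob}, which turns an arbitrary singularity
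into a sum of Koszul syzygies and makes it small compared to the rank.  We
have no substitute for this lemma in characteristic zero, and we make no
claim about gerbes there.  Nor do we treat stacks with infinitesimal
stabilizers, for which Frobenius is not representable and need not carry
vector bundles to vector bundles.

\begin{thebibliography}{99}

\bibitem{AOV}
Abramovich, D., Olsson, M., Vistoli, A., Tame stacks in positive
characteristic, Ann. Inst. Fourier 58 (2008), 1057--1091.

\bibitem{AV}
Abramovich, D., Vistoli, A., Compactifying the space of stable maps,
J. Amer. Math. Soc. 15 (2002), 27--75.

\bibitem{AH}
Alper, J., Halpern-Leistner, D., The intrinsic approach to moduli theory,
arXiv:2603.21412.

\bibitem{BHM}
Bragg, D., Hall, J., Mathur, S., Unipotent morphisms, arXiv:2110.15041.

\bibitem{Bri}
Brion, M., On linearization of line bundles, J. Math. Sci. Univ. Tokyo 22
(2015), 113--147.

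\bibitem{CLO}
Conrad, B., Lieblich, M., Olsson, M., Nagata compactification for algebraic
spaces, J. Inst. Math. Jussieu 11 (2012), 747--814.

\bibitem{dJ}
de Jong, A. J., A result of Gabber, preprint.

\bibitem{dJLS}
de Jong, A. J., Lieblich, M., Shin, M., Locally free twisted sheaves of
infinite rank, arXiv:2109.04444.

\bibitem{EHKV}
Edidin, D., Hassett, B., Kresch, A., Vistoli, A., Brauer groups and
quotient stacks, Amer. J. Math. 123 (2001), 761--777.

\bibitem{Goto}
Goto, S., Maximal Buchsbaum modules over regular local rings and a
structure theorem for generalized Cohen--Macaulay modules, Adv. Stud. Pure
Math. 11 (1987), 39--64.

\bibitem{Gro}
Gross, P., Tensor generators on schemes and stacks, Algebr. Geom. 4 (2017),
501--522.

\bibitem{Hoc}
Hochster, M., Cohen--Macaulay modules, in: Conference on Commutative
Algebra, Lecture Notes in Math. 311, Springer, 1973, 120--152.

\bibitem{Hor}
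Horrocks, G., Vector bundles on the punctured spectrum of a local ring,
Proc. London Math. Soc. 14 (1964), 689--713.

\bibitem{Hum}
Humphreys, J. E., Modular Representations of Finite Groups of Lie Type,
London Math. Soc. Lecture Note Series 326, Cambridge University Press,
2006.

\bibitem{Hun}
Huneke, C., Uniform bounds in Noetherian rings, Invent. Math. 107 (1992),
203--223.

\bibitem{KV}
Kresch, A., Vistoli, A., On coverings of Deligne--Mumford stacks and
surjectivity of the Brauer map, Bull. London Math. Soc. 36 (2004),
188--192.

\bibitem{Lie}
Lieblich, M., Twisted sheaves and the period-index problem, Compos. Math.
144 (2008), 1--31.

\bibitem{Mat1}
Mathur, S., The resolution property via Azumaya algebras,
arXiv:1711.04871.

\bibitem{Mat2}
Mathur, S., Experiments on the Brauer map in high codimension,
arXiv:2002.12205.

\bibitem{OO}
Olander, N., Olsson, M., Gerbes for trigonalizable group schemes,
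arXiv:2508.21218.

\bibitem{Ols}
Olsson, M., A boundedness theorem for Hom-stacks, Math. Res. Lett. 14
(2007), 1009--1021.

\bibitem{Sch}
Schr\"oer, S., There are enough Azumaya algebras on surfaces, Math. Ann.
321 (2001), 439--454.

\bibitem{Stacks}
The Stacks Project, {\tt https://stacks.math.columbia.edu}.

\bibitem{Tot}
Totaro, B., The resolution property for schemes and stacks, J. Reine Angew.
Math. 577 (2004), 1--22.

\end{thebibliography}

\end{document}
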